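# Verifiable Random Functions from a Random Oracle Alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** A verifiable random function (VRF) is a pseudorandom function whose key holder can prove each value correct, but cannot prove two values for one input. The known hash-based VRFs either support only a bounded number of inputs or prove statements about the circuit of a concrete primitive. When uniqueness must be perfect, black-box constructions from one-way permutations are impossible. In this work we settle the case of computational uniqueness. We construct a stateless, polynomial-time VRF with an exponentially large domain in the random oracle model, with no setup and no computational assumption. It is secure against time-unbounded adversaries making exponentially many quantum queries. Its main component is a length-doubling generator whose evaluation can be certified exactly by opening a small part of its oracle queries. We also show that uniqueness cannot be extended from values to proofs: a signature scheme with computationally unique signatures, whose key generation makes $g$ queries, can be forged with polynomially many queries after fewer than $4g$ signatures.

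## 1 Introduction

*Verifiable random functions* were introduced by Micali, Rabin and Vadhan [26]. A public key commits its owner to every value of a pseudorandom function, and the owner can later prove individual values without compromising the others. For example, proof-of-stake protocols use a VRF to hold private lotteries in which no participant can draw twice. Constructions are known from RSA-type assumptions [26], from Diffie–Hellman-type assumptions [24], and from general non-interactive proof systems [7,17].

For post-quantum use one would like a VRF that rests on a hash function only, as signatures can. So far there have been two approaches, both represented in the work of Buser et al. [9]. The first commits to all values in a Merkle tree, so key generation takes time proportional to the number of inputs. The second commits to the key of a concrete pseudorandom function and proves its evaluation in zero knowledge. This needs a circuit for that function, and a hardness assumption about the circuit. A random oracle has no small circuit.

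The evidence has suggested that nothing better is possible. Brakerski et al. [8] ruled out black-box constructions of VRFs from one-way permutations, and Fiore and Schröder [13] ruled them out from trapdoor permutations. These results concern *perfect* uniqueness, where conflicting proofs do not exist. They leave open *computational* uniqueness, where conflicting proofs are only hard to find, which is the natural notion for hash-based schemes. For verifiable delay functions, the same gap was recently closed in the negative [1,20,25].

In this work we show that for VRFs the answer is positive. A random oracle alone yields a stateless VRF on $n$-bit inputs that runs in time $\mathrm{poly}(n,\lambda)$. An adversary making $Q$ quantum queries breaks its uniqueness or pseudorandomness with advantage at most $(Q+1)2^{-\lambda}$, and uniqueness covers maliciously chosen keys. This is a feasibility result: the polynomial is far too large for practice.

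**Outline.** Section 2 describes the construction informally, and Section 3 fixes the model and a standard proof system. The contributions are in the following three sections:

- Section 4 defines a generator that tolerates a few wrong oracle answers, and a way to spot-check it that keeps most of its queries secret.
- Section 5 builds the VRF and establishes its security (Theorem 1).
- Section 6 shows that signatures which are unique as strings do not exist in the same model (Theorem 2).

All proofs are given in the appendices.

## 2 Overview of the Construction and its Analysis

We start from the tree of Goldreich, Goldwasser and Micali [15]. Each node holds a seed, and a length-doubling generator maps it to the seeds of its children. The public key commits to the root seed. The proof for an input lists commitments along the path to its leaf, together with a certificate for each application of the generator.

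Statements about committed strings can be proved in the random oracle model, provided that the statement is an ordinary circuit. A generator, however, has to call the oracle. The prover can commit to the *table* of oracle answers and prove everything else, but the verifier can check a row of this table only by learning the query behind it. If all queries are opened, the output is public. If only some are opened, a few false rows may go unnoticed, and one false row could change the output. We resolve this in three steps.

First, we make the output insensitive to a few rows. We add up each column of the table over the integers and keep one bit of the sum, at a scale well above the number of false rows and well below the standard deviation. This bit is nearly uniform. A few false rows cannot change it unless the sum lies near a rounding boundary.

Second, we need a check that opens very many rows but reveals little of the seed. We index rows by the points of $\mathbb F^3$, and obtain their queries by evaluating secret polynomials of degree $k$. The verifier opens $k$ random planes. These meet any set of more than $4|\mathbb F|$ false rows with overwhelming probability, while each query off the planes remains uniformly distributed. The tolerated error is of order $|\mathbb F|$, the standard deviation is of order $|\mathbb F|^{3/2}$, and the seed length grows only with $\log|\mathbb F|$. A large enough field therefore separates the two scales.

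Third, a sum still lies near a boundary with noticeable probability, and a dishonest prover can search for such tables. The prover must therefore either prove that a table is far from all boundaries or open it completely. This restores exact soundness but sometimes exposes an honest table. We repair the loss by taking the exclusive or over $k$ independent tables, since one unexposed table hides the result.

## 3 Oracle Model and Proofs about Committed Strings

### 3.1 Preliminaries

The oracle $H$ is a uniformly random function on a finite domain. Our scheme splits it into five independent parts $H_{\rm key},H_{\rm com},H_{\rm ch},H_{\rm tab},H_{\rm pl}$, whose inputs and outputs are bit strings of polynomial length. They are obtained from a single random oracle by domain separation. Honest algorithms are classical. Adversaries are limited only in their number of queries.

Lists marked with $\star$ fix parameters. All parameters are derived from an integer $k\ge16$, chosen in Section 5. We use the following form of the one-way-to-hiding theorem.

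**Fact 1** ([2, Theorem 3]). *Let $(H,H',X,z)$ be jointly distributed, where the functions $H,H'$ agree outside the set $X$. Suppose that $\Pr[\xi\in X\mid H',z]\le\eta$ for every point $\xi$. Then every quantum algorithm $\mathcal A$ making $Q$ queries satisfies*
$$\big|\Pr[\mathcal A^{H}(z)=1]-\Pr[\mathcal A^{H'}(z)=1]\big|\le 2Q\sqrt\eta .$$

The cited bound is $2Q\sqrt p$, where $p$ is the probability that measuring a random query of $\mathcal A^{H'}(z)$ gives a point of $X$. Our hypothesis gives $p\le\eta$.

### 3.2 Verifiable Random Functions

**Definition 1.** A VRF with $n$-bit inputs and $\lambda$-bit values consists of algorithms $\mathsf{Gen}^H\to(pk,sk)$, $\mathsf{Eval}^H(sk,x)\to(y,\pi)$ and $\mathsf{Ver}^H(pk,x,y,\pi)\to\{0,1\}$.

1. It is *perfectly complete* if honest outputs are accepted for every $H$.
2. The *uniqueness advantage* of an adversary is the probability that it outputs $pk,x,y,\pi,y',\pi'$ with $y\neq y'$ and both proofs accepted.
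3. In the *pseudorandomness game*, the adversary receives an honest $pk$ and makes any number of adaptive classical queries to $\mathsf{Eval}^H(sk,\cdot)$. At some point it names an input $x^*$, which it never submits to $\mathsf{Eval}$. It receives either the value at $x^*$ or a uniform string, and eventually outputs a bit. Its advantage is the absolute difference between its probabilities of outputting 1 in the two cases.

### 3.3 Commit-and-Prove

The material in this subsection is standard. It combines MPC-in-the-head [22] on secret-shared inputs [18] with the Fiat–Shamir transformation [12]. We spell it out because each commitment will be used in up to two proofs.

The *view* of a party in a protocol consists of its input, its random tape and the messages it receives. Two views are *consistent* if the messages that each implies for the other party are those recorded by that party.

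**Fact 2** ([6], with a full proof in [3]). *Let $m>3\tau$, and let $\Phi$ be a circuit with $m$ input strings and one output bit. There is an $m$-party synchronous protocol over private point-to-point channels, constructible and executable in polynomial time, with the following properties.*

1. *In an honest execution every party outputs the value of $\Phi$.*
2. *In an honest execution, the joint distribution of the views of any set of at most $\tau$ parties depends only on their inputs and the output.*
3. *If at most $\tau$ parties deviate, then for all random tapes the others output the value of $\Phi$ on some input vector that agrees with their own inputs.*

We fix the following data:

$\star$ a threshold $\tau=128k$ and a number of parties $m=5\tau$;

$\star$ a domain $D$ for $H_{\rm com}$, consisting of pairs (message, salt) of bounded length, and a range of size at least $2^k|D|^2$.

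Thus $H_{\rm com}$ is injective except with probability $2^{-k}$. A *digest* of a message is its image under $H_{\rm com}$ together with a salt. An honest salt consists of $k$ random bits and a serial number, which names the position of the digest in the whole construction. The verifier ignores this format.

A *sharing* of a nonempty bit string is a vector of $m$ shares, obtained by Shamir-sharing each bit [28] with a polynomial of degree at most $2\tau$ over a fixed binary field with more than $m$ elements. A *commitment* to the string is the vector of digests of the shares in a uniformly random sharing.

Distinct sharings differ in at least $3\tau$ positions. Hence, when $H_{\rm com}$ is injective, any vector $c$ of $m$ digests has a well-defined *value* $\mathrm{val}(c)$. This is the string with a sharing that agrees with the messages under $c$ in all but at most $\tau$ positions, or $\bot$ if there is no such string.

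**Definition 2.** A *statement* is a circuit $R$ without oracle gates, together with one commitment for each of its input strings. We write $\vec c$ for these commitments. The statement is *true* if their values are strings of the right lengths that satisfy $R$. It is proved as follows.

1. Run the protocol of Fact 2, where party $i$ holds the $i$-th share of each string. The circuit $\Phi$ checks that the share vectors are sharings of strings satisfying $R$. Let $h_1,\dots,h_m$ be digests of the views.
2. Compute the challenge $H_{\rm ch}(R,\vec c,\vec h)\in\{1,\dots,8\}^m$. Let $J$ be the set of positions holding 1. Let $I$ consist of the first $\min(\tau,|J|)$ elements of $J$.
3. Output $\vec h$. For each $i\in I$, also output the preimages of $h_i$ and of the $i$-th digest of each commitment.

The verifier recomputes $I$ and checks the preimages. It checks that each opened view is well formed, has the opened shares as its input, and outputs 1. Finally it checks that the opened views are pairwise consistent.

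**Lemma 1.** *Fix an injective $H_{\rm com}$, a false statement and any $\vec h$. At most a $2^{-k}$ fraction of challenges admit an accepted opening.*

**Lemma 2.** *Fix some strings, some circuits that they satisfy, and a set $I$ of at most $\tau$ parties for each circuit. Suppose that each string is an input to at most two circuits. If sharings and random tapes are chosen independently, then the joint distribution of the opened shares and views does not depend on which satisfying strings were used.*

## 4 Robust Generators

We now turn to the generator. It has the following parameters:

$\star$ a field $\mathbb F$ of size $f$, a power of two, and the row set $U=\mathbb F^3$;

$\star$ an output length $L=2k^2\binom{k+3}{3}\log_2 f$;

$\star$ an error tolerance $\Delta=4f$ and a rounding scale $B=4L\Delta$.

We take $f\ge2$ to be the least power of two with
$$f\ \ge\ 512L^2\big(k+\lceil\log_2(LB)\rceil\big).\tag{1}$$
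Since $L=O(k^5\log f)$, we have $f=O(k^{11}\log^2k)$. All parameters are therefore polynomial in $k$.

### 4.1 Seeds and Planes

A *subseed* is a $k$-tuple $p$ of polynomials in $\mathbb F[X_1,X_2,X_3]$ of total degree at most $k$. It assigns a vector $p(u)\in\mathbb F^k$ to each $u\in U$. A *seed* is a $k$-tuple $w=(p_1,\dots,p_k)$ of subseeds. By listing coefficients, we identify seeds with all bit strings of length $L/2$.

A pair $(a,b)\in\mathbb F^3\times\mathbb F$ describes the *plane* $\{u\in U: a\cdot u=b\}$. By convention this plane is empty when $a=0$. A random plane is one described by a uniform pair.

**Lemma 3.**

1. *If $E\subseteq U$ and $|E|>\Delta$, then the union of $k$ independent random planes misses $E$ with probability at most $2^{-k}$.*
2. *Let $A$ be any union of $k$ planes, let $u\notin A$, and let $p$ be a uniform subseed. Then $p(u)$ is uniform in $\mathbb F^k$ given the restriction of $p$ to $A$.*

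### 4.2 Tables and Rounding

**Definition 3.** A *table* $Z$ has a row $Z_u\in\{0,1\}^L$ for each $u\in U$. Let $s_1,\dots,s_L$ be its column sums over the integers. We put
$$\mathrm{Round}(Z)=\big(\lfloor s_i/B\rfloor\bmod 2\big)_{i\le L}.$$
The table is *safe* if $\Delta\le(s_i\bmod B)<B-\Delta$ for every $i$.

Changing at most $\Delta$ rows moves each sum by at most $\Delta$. This gives the property for which safety is designed:
$$Z\text{ is safe and }Z'\text{ differs from }Z\text{ in at most }\Delta\text{ rows}\ \Longrightarrow\ \mathrm{Round}(Z')=\mathrm{Round}(Z).\tag{2}$$

**Definition 4.** For a label $v$ and a seed $w=(p_1,\dots,p_k)$, define
$$Z^j_u=H_{\rm tab}\big(v,j,u,p_j(u)\big),\qquad G_v(w)=\bigoplus_{j=1}^k\mathrm{Round}(Z^j).$$
We read $G_v(w)\in\{0,1\}^L$ as a pair of seeds.

A certificate will reveal the following information. The *trace* of $(Z^1,\dots,Z^k)$ on a set $A\subseteq U$ records which tables are unsafe, all rows of the unsafe tables, and the rows indexed by $A$ of the safe tables.

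**Lemma 4.** *Let $A$ be a union of $k$ planes. There is a distribution $\mathcal D_A$ on $k$-tuples of tables, within statistical distance $(k+1)2^{-k}$ of uniform, under which $\bigoplus_j\mathrm{Round}(Z^j)$ is uniform and independent of the trace on $A$.*

## 5 Building the Verifiable Random Function

### 5.1 The Scheme

For an input length $n\ge1$ and a security parameter $\lambda\ge1$, we set

$\star$ $k=4(n+\lambda+2)$.

The nodes of the tree are the bit strings of length at most $n$. Each node $v$ has a seed $w_v$ and a commitment $c_v$ to that seed.

**Key generation.** The secret key $sk$ is a uniform $k$-bit string. Using $H_{\rm key}(sk,\mathsf{init})$ as coins, choose a uniform root seed and commit to it. This commitment is $pk$.

All further coins used at a node $v$ are taken from $H_{\rm key}(sk,v)$, as in Goldreich's stateless signatures [14]. A node therefore produces the same data each time it is visited.

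**Internal nodes.** At an internal node $v$, with $w_v=(p_1,\dots,p_k)$, the prover does the following.

1. Compute the tables $Z^1,\dots,Z^k$ of Definition 4, and set $(w_{v0},w_{v1})=G_v(w_v)$.
2. Form a commitment $d_v$ to $(Z^1,\dots,Z^k)$, and commitments $c_{v0},c_{v1}$ to the new seeds.
3. Let $A_v$ be the union of the $k$ planes described by $H_{\rm pl}(v,c_v,d_v)\in(\mathbb F^4)^k$.
4. For each $j$, set the flag $\varphi_j$ to 1 if $Z^j$ is unsafe and to 0 otherwise. Let $A_{v,j}=U$ if $\varphi_j=1$, and $A_{v,j}=A_v$ if $\varphi_j=0$. Put $r_{j,u}=p_j(u)$ for $u\in A_{v,j}$.
5. Prove the statement with the circuit $R_v$ below and the commitments $(c_v,d_v,c_{v0},c_{v1})$.

The circuit $R_v$ contains as constants the flags, the sets $A_{v,j}$, the vectors $r_{j,u}$ and the rows $z_{j,u}=H_{\rm tab}(v,j,u,r_{j,u})$. It takes a seed $(p_j)_j$, tables $(Z^j)_j$ and two seeds $w',w''$. It accepts exactly when

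- (a) $p_j(u)=r_{j,u}$ and $Z^j_u=z_{j,u}$ for all $j$ and all $u\in A_{v,j}$;
- (b) $Z^j$ is safe whenever $\varphi_j=0$;
- (c) $(w',w'')=\bigoplus_j\mathrm{Round}(Z^j)$.

The *certificate* of $v$ consists of $d_v,c_{v0},c_{v1}$, the flags, the vectors $r_{j,u}$ and the proof from step 5.

**Evaluation.** The value $y_x$ at an input $x$ is the first $\lambda$ bits of $w_x$. Its proof contains the certificates of the $n$ proper prefixes of $x$. It also contains a *leaf proof*, which proves that the seed committed in $c_x$ begins with $y_x$.

**Verification.** The verifier follows the path from the root, starting with the commitment $pk$. At each internal node it recomputes $A_v$, obtains the sets $A_{v,j}$ from the flags, and queries $H_{\rm tab}$ for the rows $z_{j,u}$. It then builds $R_v$ and checks the proof. Finally it checks the leaf proof.

All three algorithms run in polynomial time. Every statement made by the honest prover is satisfied by the strings it shared, whatever the oracle is. The scheme is thus perfectly complete.

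### 5.2 Security of the Scheme

For uniqueness, we show that the committed seeds along an accepted path follow the generator exactly, even if the committed tables contain false rows.

**Proposition 1.** *An adversary making $Q$ quantum queries has uniqueness advantage at most $2^{-k}+2(Q+2n+1)\sqrt{k2^{-k}}$.*

For pseudorandomness, we give the adversary the certificates of all internal nodes and the values and proofs of all leaves but one. The remaining value still looks uniform.

**Proposition 2.** *An adversary making $Q$ quantum queries to $H$ has pseudorandomness advantage at most $2^{n+1}\big(2^n(k+1)2^{-k}+2Q\,2^{-k/2}\big)$.*

Substituting the value of $k$ gives our main result.

**Theorem 1 (VRFs from a random oracle).** *For all $n,\lambda\ge1$, the scheme above is a stateless, perfectly complete VRF with $n$-bit inputs and $\lambda$-bit values. It has no setup and runs in time $\mathrm{poly}(n,\lambda)$. Every adversary making $Q$ quantum queries to the random oracle has uniqueness advantage and pseudorandomness advantage at most $(Q+1)2^{-\lambda}$.*

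## 6 Unique Signatures

In our scheme each input has one provable value, but the key holder can produce many proofs of it. We now show that this is unavoidable.

Consider a signature scheme in which $\mathsf{Gen}$ makes at most $g\ge1$ queries, while $\mathsf{Sign}$ and $\mathsf{Ver}$ are deterministic and make at most $q$ queries each. It has *completeness error* $\gamma$ if, for each message, the honest signature is rejected with probability at most $\gamma$. It is *$\varepsilon$-unique* if no classical algorithm with $g+2q$ queries finds a public key, a message and two distinct accepted signatures with probability above $\varepsilon$. Uniqueness here applies to the entire signature. Some authors use the same term for a signature with an auxiliary proof, and Theorem 1 provides schemes of that kind.

**Example 1.** Publish the hashes of $g$ long random strings, and sign the message $i\le g$ by revealing the $i$-th string. This scheme is unique and unforgeable on $g$ messages.

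We show that this example is optimal up to a factor of four. Let $\kappa$ denote the coins and oracle answers of $\mathsf{Gen}$, and let $\mu_\kappa$ be the partial oracle that $\mathsf{Gen}$ reads. For a message $x$, write $\sigma_x(H)=\mathsf{Sign}^H(sk,x)$. Let $N_x(H)$ be the set of points read when verifying this signature. Let $H^b$ be $H$ with its value at $b$ resampled independently.

**Lemma 5.** *In an $\varepsilon$-unique scheme with completeness error $\gamma$, every message $x$ satisfies*
$$\sum_b\Pr\big[\,b\notin\mathrm{dom}\,\mu_\kappa\cup N_x(H)\ \text{ and }\ \sigma_x(H^b)\ne\sigma_x(H)\,\big]\le q(\varepsilon+2\gamma).$$

Thus, apart from the queries of key generation, a signature depends essentially only on oracle values that its verifier reads. This is enough to forge.

**Theorem 2 (No unique signatures).** *Every $\varepsilon$-unique scheme with completeness error $\gamma$ and at least $4g$ messages has a classical forger that requests fewer than $4g$ signatures and makes at most $12gq$ oracle queries. It outputs an accepted signature on a new message with probability at least*
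$$\tfrac12-\gamma-12gq(\varepsilon+2\gamma).$$

**Remark 1.** Suppose that a VRF with a superpolynomial domain had computationally unique pairs $(y,\pi)$. These pairs would be unique signatures, and a forgery would predict a new value. So no such VRF is secure against all polynomial-query adversaries. As usual for black-box separations [21], the forger is efficient only in its queries. Theorem 2 therefore says nothing against schemes that add a computational assumption.

## 7 Related Work

The closest earlier results are the separations of Brakerski et al. [8] and of Fiore and Schröder [13]. Theorem 1 is consistent with both, since conflicting proofs may exist in our scheme and are only hard to find. Goldwasser and Ostrovsky [17] obtain unique values by committing to a key and proving evaluations in zero knowledge. We follow that pattern, but our proofs never refer to a circuit for the underlying primitive.

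Rosulek [27] showed that even simple zero-knowledge statements about a given one-way function require its code. Liang and Pandey [23] proposed instead to build a new function that comes with its own black-box proof system, and we share this aim. Their protocols are interactive, and part of the input of their generator is chosen by the verifier. They also show that some restriction on the input is necessary. Our certificates avoid that obstacle by not being zero-knowledge: they reveal part of the seed, and hide the output only when the seed is random.

Spot-checking a computation that is robust to wrong oracle answers appears in recent work of Guan et al. [19] and of Goldwasser and Kalai [16]. There robustness is a hypothesis on the computation. Here we must construct a robust computation that expands its seed, stays secret under the checks, and has a single provable output even on non-robust inputs. The planes are a pairwise independent sampler in the sense of Chor and Goldreich [10]. Rounding to absorb small errors is familiar from Banerjee, Peikert and Rosen [4].

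Mahmoody, Smith and Wu [25], Guan, Riazanov and Yuan [20], and Abusalah et al. [1] rule out verifiable delay functions in the random oracle model. Lemma 5 uses an idea from this line of work, namely altering oracle answers that the verifier does not read. Our forger samples a key consistent with its view, following Impagliazzo and Rudich [21] and Barak and Mahmoody [5].

## 8 Conclusion

We have determined which form of computational uniqueness a random oracle can provide on a large domain. Unique values are achievable, even against quantum queries. Unique proofs are not.

**Future work.** Our tables have $\tilde O(k^{33})$ rows, and we have made no attempt to reduce this. It would be interesting to know how efficient a black-box VRF can be. We also leave open statistical uniqueness, where for most oracles no conflicting proofs exist.

## A Proofs for Commit-and-Prove

*Proof of Lemma 1.* By injectivity, each digest has at most one opening. Call party $i$ *faulty* if one of its digests has no preimage, or if its view fails one of the individual checks. Join two non-faulty parties by an edge if their views are inconsistent, and fix a maximal matching. An *obstacle* is a faulty party or a matched pair. The obstacles are disjoint, and the verifier rejects if $I$ contains one.

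Suppose that there are at most $\tau/2$ obstacles. Their union $C$ has at most $\tau$ members. The parties outside $C$ have pairwise consistent views, hold the committed shares, and output 1. Run the protocol with their inputs and tapes, and let the members of $C$ send them the messages recorded in their views. By induction on rounds, this execution reproduces those views. By Fact 2(3), changing shares only within $C$ gives sharings of strings that satisfy $R$. These strings are the values of the commitments, so the statement is true. This is a contradiction.

There are thus more than $64k$ obstacles. Each lies in $J$ with probability at least $1/64$, independently. So none lies in $J$ with probability at most $e^{-k}$. Since $|J|$ has mean $5\tau/8$, Hoeffding's inequality gives
$$\Pr[I\ne J]\le\exp\big(-2(3\tau/8)^2/(5\tau)\big)\le e^{-7k}.$$
Finally, $e^{-k}+e^{-7k}\le2^{-k}$. ∎

*Proof of Lemma 2.* At most $2\tau$ shares of each string are opened. They are therefore uniform and independent, whatever the strings are. Given all shares, the protocol executions are independent and have output 1. By Fact 2(2), the distribution of the opened views in each execution depends only on the opened shares. ∎

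## B Proofs for the Generator

*Proof of Lemma 3.* (1) For uniform $(a,b)$, the events $a\cdot u=b$, for $u\in E$, are pairwise independent and have probability $1/f$. By Chebyshev's inequality, none occurs with probability at most $f/|E|\le1/4$. Also $\Pr[a=0]\le1/4$. So one random plane misses $E$ with probability at most $1/2$, and $k$ independent planes miss it with probability at most $2^{-k}$.

(2) Let $P$ be the product of the polynomials $a\cdot X-b$ over the nonempty planes. It has degree at most $k$, vanishes on $A$, and is nonzero at $u$. For $t\in\mathbb F^k$, the map $p\mapsto p+tP$ is a bijection on subseeds. It preserves the restriction to $A$ and shifts $p(u)$ by $tP(u)$. These shifts cover $\mathbb F^k$. ∎

*Proof of Lemma 4.* Let $N=|U\setminus A|$. By (1) we have $f\ge2k$, so $N\ge f^3-kf^2\ge f^3/2\ge2B$.

Consider a sum of $N$ fair bits modulo $2B$. Each of its nontrivial Fourier coefficients has absolute value at most
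$$\cos^N\!\big(\pi/(2B)\big)\le\exp\big(-\pi^2N/(8B^2)\big)\le\exp(-N/B^2).$$
By Fourier inversion, the sum is within statistical distance $B\exp(-N/B^2)$ of uniform. Since $B=16Lf$, we have $N/B^2\ge f/(512L^2)$. Now take a uniform table, and consider the vector of its column sums modulo $2B$ over the rows outside $A$. By (1), its distance from uniform is at most
$$LB\exp\big(-f/(512L^2)\big)\le2^{-k}.$$

Define a *smoothed* table as follows. Choose the rows in $A$ uniformly. Independently choose the above vector exactly uniformly, and then choose the remaining rows uniformly subject to it. This is possible since $N\ge2B$. A smoothed table is within distance $2^{-k}$ of a uniform one.

In a smoothed table, the vector $(s_i\bmod2B)_i$ of full column sums is uniform and independent of the rows in $A$. Hence the rows in $A$, the vector $(s_i\bmod B)_i$ and $\mathrm{Round}(Z)$ are mutually independent and uniform. Safety depends only on the second of these, and fails with probability at most $L\cdot2\Delta/B=1/2$.

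Let $\mathcal D_A$ be the distribution of $k$ independent smoothed tables, conditioned on at least one being safe. Its distance from uniform is at most $k2^{-k}+2^{-k}$. The conditioning event is determined by the trace. Given any trace in its support, the tables are independent, and the rounding of each safe table is uniform. So the exclusive or is uniform. ∎

## C Proofs for the Verifiable Random Function

*Proof of Proposition 1.* Condition on $z=(H_{\rm key},H_{\rm com},H_{\rm tab})$. We assume that $H_{\rm com}$ is injective, at a cost of $2^{-k}$. For any $pk$, define $F(pk,x)$ by starting from $\mathrm{val}(pk)$, applying the generators $G_v$ along the path to $x$, and taking the first $\lambda$ bits. Put $F(pk,x)=\bot$ if $\mathrm{val}(pk)$ is not a seed. The function $F$ is determined by $z$.

*Bad answers.* We declare some answers of the two remaining oracles to be bad.

- At an input $(R,\vec c,\vec h)$ of $H_{\rm ch}$, an answer is bad if the statement is false and this challenge admits an accepted opening.
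- Let $(v,c,d)$ be an input of $H_{\rm pl}$ such that $\mathrm{val}(c)$ is a seed $(p_j)_j$ and $\mathrm{val}(d)$ is a tuple of tables $(Z^j)_j$. Put
$$E_j=\{u: Z^j_u\ne H_{\rm tab}(v,j,u,p_j(u))\}.$$
An answer is bad if its planes miss some $E_j$ with $|E_j|>\Delta$.

No other answers are bad. Badness is determined by $z$. By Lemmas 1 and 3(1), at most a $k2^{-k}$ fraction of the answers at each input is bad.

*Oracles without bad answers.* Suppose that $H_{\rm ch}$ and $H_{\rm pl}$ give no bad answer, and that $(pk,x,y,\pi)$ is accepted. Then every statement proved in $\pi$ is true. Fix an internal node $v$ on the path, and consider the sets $E_j$ for $(v,c_v,d_v)$. Condition (a) gives $E_j\cap A_{v,j}=\emptyset$.

If $\varphi_j=1$, then $E_j$ is empty. If $\varphi_j=0$, then the planes miss $E_j$, so $|E_j|\le\Delta$, and the committed table is safe by (b). In both cases, using (2) in the second, the committed table has the same rounding as the true table. By (c),
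$$\big(\mathrm{val}(c_{v0}),\mathrm{val}(c_{v1})\big)=G_v(\mathrm{val}(c_v)).$$
Induction along the path, followed by the leaf statement, gives $y=F(pk,x)$.

*Removing bad answers.* Obtain $H'$ from $(H_{\rm ch},H_{\rm pl})$ by replacing each bad answer with an independent uniform answer that is not bad. Let $X$ be the set of changed inputs. At each input, the new answer has the same distribution whether or not it was replaced. So $X$ is independent of $H'$ given $z$, and $\Pr[\xi\in X\mid H',z]\le k2^{-k}$.

Consider the algorithm that is given $z$, runs the adversary, and selects one of its two values that differs from $F(pk,x)$. It outputs 1 if such a value exists and the corresponding proof is accepted. This algorithm makes at most $Q+2n+1$ queries to $(H_{\rm ch},H_{\rm pl})$. With the real oracles, it outputs 1 whenever the adversary breaks uniqueness. With $H'$ it never does. Fact 1 gives the bound. ∎

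*Proof of Proposition 2.* Fix a leaf $x$. Let $\mathsf{Pub}$ consist of $pk$, the certificates of all internal nodes, and the values and leaf proofs of all leaves other than $x$.

Let $\mathcal B_x$ be the algorithm that receives $\mathsf{Pub}$ and a challenge $y^*$, and runs the adversary, answering evaluation queries from $\mathsf{Pub}$. It outputs 0 if the adversary asks to evaluate $x$ or names some $x^*\ne x$. Otherwise it outputs the adversary's bit. The adversary's advantage is at most the sum, over all $x$, of the advantage of $\mathcal B_x$ in distinguishing $y^*=y_x$ from a uniform $y^*$. We bound each term in four steps.

*Step 1: sampling the answers first.* Generate the whole tree, apart from the leaf proof at $x$. The *honest points* are the inputs of $H_{\rm key}$, $H_{\rm com}$ and $H_{\rm tab}$ used in doing so. They are distinct, because each contains its own name: a node label or $\mathsf{init}$, a serial number, or a triple $(v,j,u)$. The set of names is fixed in advance.

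The real experiment is therefore equivalent to the following one. Independently and uniformly, sample an oracle $H^0$, the key $sk$, all coins, all digests and all tables. Compute the tree from these, using $H^0$ for planes and challenges. Let $H$ be $H^0$ overwritten with the sampled answers at all honest points.

In this description, each $A_v$ is determined by $H^0$ and the digests. The seeds of the children of $v$ are determined by the tables of $v$.

*Step 2: smoothing the tables.* Now sample the tables of each internal node $v$ from $\mathcal D_{A_v}$, independently across nodes. There are fewer than $2^n$ internal nodes. By Lemma 4, the whole experiment changes by statistical distance at most
$$\delta=2^n(k+1)2^{-k}.$$
All circuits are still satisfied by the shared strings. We work in this experiment from now on.

*Step 3: what remains hidden.* Let $Y_1$ consist of $H^0$, all digests, and the trace on $A_v$ of the tables of every internal node $v$. The root seed is a fresh coin, so Lemma 4 shows that all seeds of the tree are independent and uniform given $Y_1$.

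Let $Y_2$ consist of the published vectors $r_{j,u}$ of all internal nodes, and the values of all leaves other than $x$. The positions of these vectors are determined by $Y_1$. The pair $(Y_1,Y_2)$ determines every circuit, and hence every set $I$ of opened parties.

Let $Y_3$ consist of the opened shares, views and salts. The sharing coins, random tapes, salts and $sk$ are independent of $Y_1$, the seeds and the tables. Each seed is used in at most two proofs, and each tuple of tables in one. By Lemma 2, the distribution of $Y_3$ given $Y_1$, the seeds and the tables depends only on $(Y_1,Y_2)$.

Put $Y=(Y_1,Y_2,Y_3)$. It follows that, given $Y$:

1. the seeds are independent, and uniform subject to the values recorded in $Y_2$;
2. $sk$ and the random parts of the unopened salts are uniform and independent of the seeds.

In particular $y_x$ is uniform given $Y$, because $Y_2$ records nothing about $w_x$.

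*Step 4: removing the hidden points.* Let $H^1$ be $H^0$ overwritten only at the opened points of $H_{\rm com}$ and at the honest points of $H_{\rm tab}$ with $u\in A_{v,j}$. Both $H^1$ and $\mathsf{Pub}$ are functions of $Y$. The oracles $H$ and $H^1$ agree outside the set $X$ of remaining honest points.

For either choice of challenge, every point $\xi$ satisfies $\Pr[\xi\in X\mid Y,y^*]\le2^{-k}$:

- A point of $H_{\rm key}$ lies in $X$ only if it contains $sk$.
- A point of $H_{\rm com}$ lies in $X$ only if its serial number names an unopened digest and it contains the $k$ random bits of that digest's salt.
- A point $(v,j,u,r)$ of $H_{\rm tab}$ lies in $X$ only if $u\notin A_{v,j}$ and $r=p_j(u)$, where $p_j$ is the $j$-th subseed of $w_v$. In that case $A_{v,j}=A_v$, and Lemma 3(2) gives probability $f^{-k}$.

By Fact 1, replacing $H$ with $H^1$ changes the acceptance probability of $\mathcal B_x$ by at most $2Q\,2^{-k/2}$. After this replacement, the two choices of challenge give the same distribution of $(H^1,\mathsf{Pub},y^*)$. The advantage of $\mathcal B_x$ is therefore at most $2(\delta+2Q\,2^{-k/2})$. Summing over the $2^n$ leaves proves the proposition. ∎

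*Proof of Theorem 1.* Completeness and efficiency were noted in Section 5.1. Since $k\ge16$, we have $k+1\le2^{k/2}$. The bound of Proposition 1 is then at most
$$2^{-k}+(Q+1)(2n+1)2^{-n-\lambda-1}\le(Q+1)2^{-\lambda},$$
using $(2n+1)2^{-n-1}\le3/4$. The bound of Proposition 2 is at most
$$2^{2n+1-k/2}+Q\,2^{n+2-k/2}\le(Q+1)2^{-\lambda}.$$
∎

## D Proofs for Unique Signatures

*Proof of Lemma 5.* Resampling $b$ can change the signature only if $\mathsf{Sign}$ queries $b$. For $i\le q$, let $b_i$ be the $i$-th distinct point outside $\mathrm{dom}\,\mu_\kappa$ queried by $\mathsf{Sign}^H(sk,x)$. Put $\tilde H=H^{b_i}$, or $\tilde H=H$ if there is no such point.

The point $b_i$ is determined by $\kappa$ and the earlier answers. So it is the same for $H$ and $\tilde H$, and the triples $(\kappa,H,\tilde H)$ and $(\kappa,\tilde H,H)$ have the same distribution. An algorithm whose oracle is $\tilde H$ can therefore run $\mathsf{Gen}$ and compute $\sigma_x(\tilde H)$. It can also compute $\sigma_x(H)$, by signing again and answering $b_i$ with a fresh value. This takes at most $g+2q$ queries.

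Except with probability $2\gamma$, each signature is accepted under its own oracle. If in addition $b_i\notin N_x(H)$, then both are accepted under $\tilde H$. Hence
$$\Pr\big[b_i\notin N_x(H)\text{ and }\sigma_x(\tilde H)\ne\sigma_x(H)\big]\le\varepsilon+2\gamma .$$
Summing over $i$ proves the lemma. ∎

*Proof of Theorem 2.* Fix distinct messages $x_1,\dots,x_{4g}$. We define a process with $4g$ rounds. Its view $W_t$ after $t$ rounds consists of $pk$, the keys it has sampled, the signatures it has received, and the partial oracle $T_t$ of all values it has read. Round $t+1$ has three steps.

1. Using fresh coins, sample $\kappa'$ from the conditional distribution of $\kappa$ given $W_t$.
2. Sign $x_{t+1}$ with the secret key of $\kappa'$, obtaining $\sigma'$, and run $\mathsf{Ver}(pk,x_{t+1},\sigma')$. In both computations, answer queries in $\mathrm{dom}\,\mu_{\kappa'}$ from $\mu_{\kappa'}$, and read all other answers from $H$.
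3. Request the true signature on $x_{t+1}$, and verify it using $H$.

The forger chooses $t\in\{0,\dots,4g-1\}$ uniformly. It stops after step 2 of round $t+1$ and outputs $(x_{t+1},\sigma')$. This meets the stated query bounds. Put $\theta=4gq(\varepsilon+2\gamma)$.

*The unread oracle is nearly uniform.* Fix $t$. Let $H^\circ$ be a fresh uniform oracle overwritten by $T_t\cup\mu_\kappa$. We claim that $(\kappa,W_t,H)$ and $(\kappa,W_t,H^\circ)$ are within statistical distance $\theta$.

Fix $\kappa$ and the coins of the process. Then $H$ is uniform subject to $\mu_\kappa$, and $W_t$ is a function of $H$. For a given value of $W_t$, let $\mathcal Z$ be the set of oracles that produce it. This set lies in the product set $\mathcal C$ of oracles extending $T_t\cup\mu_\kappa$. Let $\alpha$ be its density in $\mathcal C$. The uniform distributions on $\mathcal Z$ and on $\mathcal C$ are at distance $1-\alpha$.

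The Efron–Stein inequality [11] states that a function $\psi$ of independent coordinates satisfies $\mathrm{Var}\,\psi\le\frac12\sum_b\mathbb E\big(\psi(H)-\psi(H^b)\big)^2$. Apply it to the indicator of $\mathcal Z$ on $\mathcal C$, and divide by $\alpha$:
$$1-\alpha\ \le\sum_{b\notin\mathrm{dom}(T_t\cup\mu_\kappa)}\Pr\big[H^b\notin\mathcal Z\mid H\in\mathcal Z\big].$$
Resampling such a point $b$ changes $W_t$ only if it changes one of the $t$ received signatures. Moreover $\mathrm{dom}\,T_t$ contains $N_{x_j}(H)$ for every $j\le t$. Averaging and applying Lemma 5 to these $t$ messages gives $\mathbb E[1-\alpha]\le tq(\varepsilon+2\gamma)\le\theta$. This proves the claim.

*Few rounds reveal new queries of key generation.* Let $\beta_t$ be the probability that step 2 of round $t+1$ reads from $H$ a point of $\mathrm{dom}\,\mu_\kappa\setminus\mathrm{dom}\,T_t$. Let $\beta'_t$ be the corresponding probability for step 3. Either event adds a new point of $\mathrm{dom}\,\mu_\kappa$ to the view. Hence $\sum_t\beta_t\le g$ and $\sum_t\beta'_t\le g$.

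*Success in one round.* Let $H'$ be the fresh oracle underlying $H^\circ$, overwritten instead by $T_t\cup\mu_{\kappa'}$. This is well defined because $\kappa'$ is consistent with $W_t$. The triple $(\kappa',W_t,H')$ has the same distribution as $(\kappa,W_t,H^\circ)$. Carry out step 2 with $H^\circ$ in place of $H$. The claim has two consequences.

- Except with probability $\beta_t+\theta$, step 2 reads from $H^\circ$ no point of $\mathrm{dom}\,\mu_\kappa\setminus\mathrm{dom}\,T_t$. It then coincides with signing and verifying under $H'$ with the key $\kappa'$.
- Except with probability $\gamma+\beta'_t+\theta$, the verification under $H'$ accepts and reads no point of $\mathrm{dom}\,\mu_{\kappa'}\setminus\mathrm{dom}\,T_t$.

When both hold, every answer given to the verifier agrees with $H^\circ$, so $\sigma'$ is accepted under $H^\circ$. Returning from $H^\circ$ to $H$ costs another $\theta$. Thus the forgery of round $t+1$ is accepted with probability at least $1-\beta_t-\beta'_t-\gamma-3\theta$. Averaging over the $4g$ values of $t$ gives at least $\frac12-\gamma-3\theta$, as required. ∎
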